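# An exact criterion for absolutely continuous spectrum of primitive inflations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baake, Gähler and Mañibo proved that a primitive inflation has no absolutely continuous diffraction if the top Lyapunov exponent of its Fourier cocycle is less than $\frac12\log\lambda$. We prove the converse for self-affine tilings of finite local complexity in every dimension. More precisely, the absolutely continuous spectrum is Lebesgue, with multiplicity the number of exponents equal to $\frac12\log\lambda$. In dimension one we express this number through periodic orbits. It follows that a primitive substitution, of constant length or not, has singular spectrum unless its matrix has an eigenvalue of modulus $\sqrt\lambda$. We also prove that all two-letter substitutions and all bijective substitutions have singular spectrum.

## 1. Introduction

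### 1.1 Setting

Write $e(t)=e^{2\pi it}$. Matrix norms are operator norms. We treat two settings.

**(T) Tilings.** Prototiles $T_1,\dots,T_m\subset\mathbb R^d$ (labelled compact sets, each the closure of its interior) and an expansive linear map $Q$ satisfy $QT_b=\bigcup_a(T_a+D_{ab})$, with disjoint interiors. The matrix $M=(\#D_{ab})$ is primitive, with Perron–Frobenius eigenvalue $\lambda=|\det Q|$. The tilings in the hull have finite local complexity (FLC) and no nonzero periods. Let $\Gamma\subset\mathbb R^d$ be a countable group that contains all $D_{ab}$ and satisfies $Q\Gamma\subset\Gamma$. Put $A=Q|_\Gamma$.

**(S) Substitutions.** Here $\varrho$ is a primitive aperiodic substitution on $m$ letters, with matrix $M$, Perron–Frobenius eigenvalue $\lambda$ and positive left eigenvector $\ell$. Put $\Gamma=\mathbb Z^m$ and $A=M$. Let $D_{ab}$ consist of the abelianisations of the words $w$ such that $wa$ is a prefix of $\varrho(b)$. For a positive vector $s$, the *flow with lengths $s$* is the suspension of the subshift in which the letter $a$ has length $s_a$.

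In both settings let $\widehat\Gamma$ be the compact dual group, written additively, and let $Sx=x\circ A$. Define

$$B(x)_{ab}=\sum_{z\in D_{ab}}x(z),\qquad B^{(n)}(x)=B(x)B(Sx)\cdots B(S^{n-1}x).$$

Then $B^{(n)}$ is the corresponding matrix of the $n$-th power of the inflation, and $B(0)=M$. For a closed subgroup $X$ with $SX=X$, and with Haar probability measure $dx$, put

$$\mathcal L_j(X)=\inf_{n\ge1}\frac1n\int_X\log\|\wedge^jB^{(n)}\|\,dx,\qquad r(X)=\max\{j\ge0:\mathcal L_j(X)=\tfrac j2\log\lambda\}.$$

For the groups used below, $\mathcal L_j\le\frac j2\log\lambda$. So if $S$ is ergodic on $X$, then $r(X)$ counts the Lyapunov exponents equal to $\frac12\log\lambda$.

In (T), $S$ is ergodic on $\widehat\Gamma$, because $A$ is injective and has no nonzero periodic point. Each $k\in\mathbb R^d$ gives a character $\iota k:z\mapsto e(k\cdot z)$, and $B(\iota k)$ is the Fourier matrix of [BGM]. Put $\chi^B(k)=\limsup\frac1n\log\|B^{(n)}(\iota k)\|$.

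In (S), $\widehat\Gamma=\mathbb T^m$ and $S=M^T$. The closure $X_\ell$ of $\mathbb R\ell$ in $\mathbb T^m$ is the dual of $G=\sum_a\mathbb Z\ell_a$. The flow with lengths $\ell$ is an instance of (T) with group $G$, and its cocycle is $B|_{X_\ell}$.

### 1.2 Previous results

Building on [BFGR], Baake, Gähler and Mañibo [BGM] showed that $\chi^B\le\frac12\log\lambda$ almost everywhere. Their main theorem says that the diffraction is singular if $\det B\not\equiv0$ and $\chi^B\le\frac12\log\lambda-\varepsilon$ almost everywhere. See [BGKMM] for a recent account.

Bufetov and Solomyak obtained such sufficient conditions for the dynamical spectrum of flows [BS1], and of subshifts with irreducible characteristic polynomial [BS2]. Yaari [Y] treated reducible cases, and Solomyak and Treviño [ST] extended the spectral cocycle to higher-dimensional tilings. Whether the condition is necessary is left open in [BS2].

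For constant length, Berlinkov and Solomyak [BeS] proved that absolutely continuous spectrum requires an eigenvalue of $M$ of modulus $\sqrt\lambda$. Abelian bijective substitutions are singular [Q, Ba, BGM], and the non-abelian case is left open in [Ma]. Large classes of two-letter substitutions are singular [Ma, RS, So3], and the general two-letter case is stated as open in [So3].

### 1.3 New results

**Theorem A.** *In setting* (T), *let $r=r(\widehat\Gamma)$. The absolutely continuous part of the dynamical spectrum is Lebesgue of constant multiplicity $r$. The density of the diffraction matrix $(\widehat\Upsilon_{ab})$ of* [BGM] *has rank $r$ almost everywhere. In particular, exactly one of the following holds.*

1. *The dynamical spectrum and the diffraction are singular, and $\chi^B\le\frac12\log\lambda-\varepsilon$ a.e. for some $\varepsilon>0$.*
2. *Both have a Lebesgue component, and $\chi^B=\frac12\log\lambda$ a.e.*

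No condition on $\det B$ is needed. We do need FLC, which the sufficient condition in [BGM] does not.

If $S^px=x$, let $N(x)$ be the number of eigenvalues of $B^{(p)}(x)$ of modulus $\lambda^{p/2}$, counted with algebraic multiplicity. It does not depend on the choice of $p$.

**Theorem B.** *In setting* (S), *let $r=r(X_\ell)$ be the Lebesgue multiplicity of the flow with lengths $\ell$.*

1. *$r$ is the minimum of $N(x)$ over the periodic points $x\in X_\ell$, and the minimum is attained at a rational point. In particular, $M$ has at least $r$ eigenvalues of modulus $\sqrt\lambda$.*
2. *Let $c$ be the greatest common divisor of the coefficients of the trigonometric polynomial $k\mapsto\det B(k\ell)$. Then $c^2/\lambda^r$ is an algebraic integer.*

Thus singularity of this flow can always be certified by the eigenvalues of one matrix over a cyclotomic field.

To treat the subshift, replace $\varrho$ by a power so that no ratio of two distinct nonzero eigenvalues of $M$ is a root of unity. Let $\mathbf 1=(1,\dots,1)$, and let $X_{\mathbf 1}$ be the subtorus whose tangent space is spanned by the vectors $S^n\mathbf 1$, $n\ge m$. Then $SX_{\mathbf 1}=X_{\mathbf 1}\supset X_\ell$. If the characteristic polynomial is irreducible, both tori equal $\mathbb T^m$.

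**Theorem C.**

1. *If $r(X_\ell)=0$, then the subshift and the flows with all lengths $s$ have singular spectrum.*
2. *For the subshift the following are equivalent:*
   - (a) *the spectrum is not purely singular;*
   - (b) *there is a Lebesgue component;*
   - (c) $\mathcal L_1(X_{\mathbf 1})=\frac12\log\lambda$;
   - (d) *$N(x)\ge1$ for every periodic $x\in X_{\mathbf 1}$.*

Part 2 shows that the condition of [BS2] is necessary.

**Corollary D.** *The subshift and the flows with all lengths have singular spectrum in each of the following cases.*

1. *$M$ has no eigenvalue of modulus $\sqrt\lambda$. This holds if the characteristic polynomial is irreducible and either $\lambda$ is a Pisot or Salem number or $|\det M|\ne1$.*
2. *The alphabet has two letters.*
3. *$\lambda$ is not an algebraic unit, and the words $\varrho(a)$ have distinct first letters or distinct last letters. This includes every bijective substitution of constant length.*

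The main idea is to magnify the diffraction measure at a typical frequency. The magnifications converge to a constant matrix times Lebesgue measure. Renormalisation carries this exact information to every limit point of the orbit under $S$, including periodic points.

## 2. Twisted diffraction measures

The systems above are minimal and uniquely ergodic [Q, So1, LMS]. Tile boundaries are Lebesgue null [Pr], and every tiling decomposes uniquely into level-$n$ supertiles [Mo, So2]. Write $(\Omega,\mu)$ for the tiling system. In (T), the inflation $\varrho$ is a $\mu$-preserving homeomorphism of $\Omega$. Since boundaries are null, the probability that a given ball lies in one level-$n$ supertile tends to $1$.

Put $C^{(n)}=\lambda^{-n/2}B^{(n)}$. The letter $K$ denotes constants independent of $n$.

In (T), put $\Theta=Q^T$ and $z_*=z$, and call $p$ the *position* of $T_a+p$. In (S), put $\Theta=\lambda$ and $z_*=\langle s,z\rangle$, and take left endpoints as positions. Normalise all length vectors, including $\ell$, to have mean tile length $1$. Then $s_n=\lambda^{-n}S^ns$ is normalised and tends to $\ell$. In both settings let $\iota t$ be the character $z\mapsto e(t\cdot z_*)$, so that $\iota t=ts$ in (S).

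Any two tiles of a tiling have a displacement $z\in\Gamma$, with $z_*$ the difference of their positions. In (S), $z$ is the signed abelianisation of the word between the two positions. Let $\nu_a$ be the density of tiles of type $a$. Let $\nu(z)_{ab}$ be the density of pairs in which a tile of type $a$ is displaced by $z$ from a tile of type $b$. In (S) these numbers do not depend on $s$. For $x\in\widehat\Gamma$ put

$$\gamma_x=\sum_z\nu(z)x(z)\,\delta_{z_*}.$$

This sum is locally finite and translation bounded. Let $\sigma_x$ be its *transform*, by which we mean the Fourier transform with kernel $e(t\cdot u)$. Up to a constant factor, $\sigma_0$ is the diffraction matrix.

We have

$$H_n(x):=C^{(n)}(x)\operatorname{diag}(\nu_a)\,C^{(n)}(x)^*=\sum_z\nu^{(n)}(z)x(z),$$

where $\nu^{(n)}(z)$ counts only the pairs in a common level-$n$ supertile. Since $\nu^{(n)}(z)\uparrow\nu(z)$,

$$H_n(x+\iota t)\,dt\longrightarrow\sigma_x. \tag{1}$$

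The convergence holds against each Schwartz function, uniformly in $x$. By positivity it also holds vaguely, and $\sigma_x$ is a measure with positive semidefinite values.

The measure $\sigma_x$ is vaguely continuous in $x$, and in $(x,s)$ in setting (S). Also $\sigma_{x+\iota t}(E)=\sigma_x(E+t)$. By compactness of $\widehat\Gamma$, these measures are uniformly translation bounded. Let $h_x$ be the density of the absolutely continuous part of $\sigma_x$. We write $\sigma_{x,s}$ and $h_{x,s}$ when the lengths matter.

**Covariance.** Let the tiles of a tiling have positions $p_i$, types $a_i$ and displacements $z_i$ from a reference tile. For $\varphi\in C_c^\infty$ put

$$\xi_x(\varphi)=\sum_ix(z_i)\varphi(p_i)\,\mathbf e_{a_i}\in\mathbb C^m.$$

Changing the reference tile multiplies $\xi_x$ by a scalar of modulus one. With $\widehat\varphi(t)=\int e(-t\cdot u)\varphi(u)\,du$, summing over pairs of tiles gives

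$$\int_\Omega\xi_x(\varphi)\,\xi_x(\psi)^*\,d\mu=\int\widehat\varphi\,\overline{\widehat\psi}\,d\sigma_x. \tag{2}$$

**Renormalisation.** Define the magnification $\sigma_x^{[n]}(E)=\lambda^n\sigma_x(\Theta^{-n}E)$. From (1) and $H_{n+j}=C^{(n)}(H_j\circ S^n)C^{(n)*}$ we get

$$\sigma_x^{[n]}=F_n\,\sigma_{S^nx}\,F_n^*,\qquad F_n(t)=C^{(n)}(x+\iota\Theta^{-n}t). \tag{3}$$

In (S), the measure on the right is taken with lengths $s_n$.

**Multiplicity.** Let $V_n\subset L^2(\mu)$ be the closed span of the functions $\sum_p\varphi(p)$, where $p$ runs over the positions of the level-$n$ supertiles of one type. These spaces are translation invariant and increasing. The space $V_n$ contains every $L^2$ function of the type and position of the supertile over the origin. These supertiles exhaust space almost surely, so $\bigcup V_n$ is dense.

Apply (2), with $x=0$, to the supertilings. It shows that the absolutely continuous spectrum has multiplicity function

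$$\mathfrak m(k)=\sup_n\operatorname{rank}h_0(\Theta^nk). \tag{4}$$

In (S), read $h_{0,s_n}$ for $h_0$.

**Regular points.** Fix a centred ellipsoid $\mathcal E$ with $\Theta^{-1}\mathcal E\subset\mathcal E$. Call $x$ *regular* if there is a matrix $H(x)$ such that

$$\epsilon_n:=\lambda^n\,|\sigma_x-H(x)\,dt|(\Theta^{-n}\mathcal E)\to0\qquad(n\to+\infty).$$

The Vitali covering lemma, and hence Lebesgue's differentiation theorem, holds for translates of a nested family of centred ellipsoids. So for every $x$ and a.e. $t$, the point $x+\iota t$ is regular and $H(x+\iota t)=h_x(t)$. By Fubini, almost every point of any closed subgroup containing $\iota(\mathbb R^d)$ is regular.

At a regular point,

$$\int|\phi|\,d\bigl|\sigma_x^{[n]}-H(x)\,dt\bigr|\to0 \tag{5}$$

for Schwartz functions $\phi$, and also for $\phi=(1+t^2)^{-1}$ when $d=1$. Indeed, the measure in (5) gives $\Theta^j\mathcal E$ the mass $\lambda^j\epsilon_{n-j}$, and $(\epsilon_i)_{i\in\mathbb Z}$ is bounded by translation boundedness. Sum over $\mathcal E$ and the shells $\Theta^{j+1}\mathcal E\setminus\Theta^j\mathcal E$, and use dominated convergence.

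Suppose $X\supset\iota(\mathbb R^d)$. Then $\int_Xx(z)\,dx=0$ unless $z_*=0$, so

$$\int_X\operatorname{tr}H_n\,dx=\sum_a\nu_a. \tag{6}$$

With Jensen's inequality this gives $\mathcal L_j(X)\le\frac j2\log\lambda$, as in [BGM].

The next lemma is a matrix form of an argument familiar from Riesz products; compare [Bo]. We use Komlós' theorem [Ko]: an $L^1$-bounded sequence has a subsequence all of whose subsequences are Cesàro convergent almost everywhere.

**Lemma 1.** *Let $X=SX\supset\iota(\mathbb R^d)$ and $r=r(X)$. Then $\operatorname{rank}H\ge r$ on a subset of $X$ of positive measure.*

*Proof.* Assume $r\ge1$. Write $\alpha_1\ge\dots\ge\alpha_m$ for the eigenvalues of a positive semidefinite matrix. We have

$$(\alpha_1\cdots\alpha_r)(H_n)\ge(\min\nu_a)^r\,\|\wedge^rC^{(n)}\|^2,\qquad\int_X\log\|\wedge^rC^{(n)}\|\ge0.$$

By (6), $\int\log\alpha_i(H_n)\le K$ for each $i$. Hence $\int\log\alpha_r(H_n)\ge-K$.

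The function $\Phi=(\alpha_r+\dots+\alpha_m)^{1/2}$ is continuous. It is concave because $\alpha_r+\dots+\alpha_m$ is a minimum of linear functions. By Jensen, $\int\Phi(H_n)\ge c_0>0$ for all $n$.

By Komlós' theorem, the Cesàro means $\bar H_N$ of some subsequence converge a.e. to a limit $H^\circ$. Concavity gives $\int\Phi(\bar H_N)\ge c_0$. By (6) the functions $\Phi(\bar H_N)$ are bounded in $L^2$, so $\int\Phi(H^\circ)\ge c_0$. Thus $\operatorname{rank}H^\circ\ge r$ on a set of positive measure.

Finally, (1), Fubini and Fatou give $\sigma_x\ge H^\circ(x+\iota t)\,dt$ for a.e. $x$. So $H\ge H^\circ$ a.e. ∎

## 3. Proof of Theorem A

Write $h=h_0$. By (3),

$$h(k)=C^{(n)}(\iota k)\,h(\Theta^nk)\,C^{(n)}(\iota k)^*\quad\text{a.e.} \tag{7}$$

**Step 1: $\mathfrak m=\operatorname{rank}h$ a.e.** By analyticity, the rank of $C^{(n)}(\iota k)$ is a.e. constant. This constant is nonincreasing in $n$, so it is the same for some $n$ and $n+1$. Then, for a.e. $k$, the matrix $C^{(1)}(\iota k)$ is injective on the range of $C^{(n)}(\iota\Theta k)$. By (7) that range contains the range of $h(\Theta k)$. So $\operatorname{rank}h(k)=\operatorname{rank}h(\Theta k)$ a.e., and (4) gives the claim.

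**Step 2: $\operatorname{rank}h\le r$ a.e.** This step adapts the known sufficient conditions.

For $z\in\Gamma\setminus\{0\}$, the points $Q^nz$ are uniformly separated. Choose a probability density $w$ whose Fourier transform is supported in a small ball; then $w>0$ a.e. The functions $e(k\cdot Q^nz)$ are orthonormal in $L^2(w\,dk)$ and bounded, so their averages tend to zero a.e. Hence, for a.e. $k$, the orbit $S^n\iota k$ is equidistributed in $\widehat\Gamma$.

Fix $N$ and $\delta>0$. Cutting a product into blocks of length $N$ and averaging over the $N$ offsets gives

$$\log\|\wedge^jB^{(n)}(x)\|\le\frac1N\sum_{i<n}\log\bigl(\delta+\|\wedge^jB^{(N)}(S^ix)\|\bigr)+O(1).$$

Divide by $n$, let $n\to\infty$, let $\delta\to0$, and take the infimum over $N$. For a.e. $k$ we obtain

$$\limsup\tfrac1n\log\|\wedge^jB^{(n)}(\iota k)\|\le\mathcal L_j(\widehat\Gamma). \tag{8}$$

In particular $\wedge^{r+1}C^{(n)}(\iota k)\to0$.

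By translation boundedness, the integrals of $\operatorname{tr}h(\Theta^nk)$ over a fixed ball are bounded in $n$. So Fatou's lemma gives

$$\liminf_n\|h(\Theta^nk)\|<\infty\quad\text{a.e.} \tag{9}$$

Taking exterior powers in (7) now gives $\wedge^{r+1}h=0$ a.e.

**Step 3: $\mathfrak m\ge r$ a.e.** By Lemma 1 and ergodicity, there is a regular $x$ with $\operatorname{rank}H(x)\ge r$ and $S^nx\to0$ along a subsequence. Restrict $n$ to this subsequence.

For a tiling $\mathcal T$, let $p_u$ be the position of the tile containing $u$. For fixed $u$ this tile is almost surely unique. Put

$$W_n(\mathcal T,\psi)=\lambda^{-n/2}\sum_{T_a+p\,\in\,\varrho^n\mathcal T}x(p-Q^np_0)\,\psi(Q^{-n}p)\,\mathbf e_a.$$

Since $\varrho$ preserves $\mu$, (2) and (5) give

$$\int W_n(\cdot,\psi)W_n(\cdot,\varphi)^*d\mu=\int\widehat\psi\,\overline{\widehat\varphi}\,d\sigma_x^{[n]}\longrightarrow H(x)\int\widehat\psi\,\overline{\widehat\varphi}\,dt. \tag{10}$$

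Fix a nonzero $\varphi\in C_c^\infty$ and let $f_n=W_n(\cdot,\varphi)$. We claim that $(f_n)$ is precompact in $L^2(\mu;\mathbb C^m)$.

Let $\mathcal B$ be an open ball about $0$ that contains all prototiles. For a tile of $\mathcal T$ with position $q$, consider the smooth function

$$u\mapsto\lambda^{-n/2}\sum_{T_a+p\,\in\,\varrho^n\mathcal T}x(p-Q^nq)\,\varphi(Q^{-n}p-q-u)\,\mathbf e_a,\qquad u\in\mathcal B.$$

It depends only on $n$ and on the translation class $\omega$ of the marked patch of some fixed radius around that tile. Call it $g_{n,\omega}$. By FLC there are finitely many classes, and by minimality each has a density $\nu_\omega>0$.

If a tile of class $\omega$ has position $q\in\mathcal B$, then $|g_{n,\omega}(-q)|=|f_n(\mathcal T)|$. The number of tiles with position in $\mathcal B$ is bounded. Summing over these tiles and integrating gives

$$\nu_\omega\int_{\mathcal B}|g_{n,\omega}|^2\le K\|f_n\|^2,$$

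which is bounded by (10). The same argument with $\partial_i\varphi$ bounds the first derivatives. By Rellich's theorem, each sequence $(g_{n,\omega})_n$ is precompact in $L^2(\mathcal B)$.

Moreover $f_n(\mathcal T)=g_{n,\omega}(-p_0)$, where $\omega$ is the class of the tile over $0$. Therefore

$$\|f_n-f_{n'}\|^2\le\sum_\omega\nu_\omega\|g_{n,\omega}-g_{n',\omega}\|_{L^2(\mathcal B)}^2,$$

and the claim follows.

Let $f$ be a limit point of $(f_n)$. For fixed $u$,

$$f_n(\mathcal T-u)=(S^nx)(p_0-p_u)\;W_n(\mathcal T,\varphi(\cdot-u)).$$

The difference $p_0-p_u$ takes finitely many values, so the scalar factor tends to $1$ uniformly. By (10),

$$\int f(\mathcal T-u)f(\mathcal T)^*d\mu=H(x)\int e(-t\cdot u)\,|\widehat\varphi(t)|^2dt.$$

So the components of $f$ have matrix spectral measure $H(x)|\widehat\varphi|^2dt$. Since $\widehat\varphi\ne0$ a.e., we get $\mathfrak m\ge r$ a.e.

The three steps give $\mathfrak m=\operatorname{rank}h=r$ a.e. If $r=0$, alternative 1 follows from (8). If $r\ge1$, then (7) and (9) show that $C^{(n)}(\iota k)\not\to0$ for a.e. $k$. With (8), this gives alternative 2. ∎

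## 4. Magnification in dimension one

From now on we are in setting (S). The lengths are $\ell$ unless a subscript $s$ is shown.

**Lemma 2.** *Fix $s$, and put $P_j(x)=\int(1+t^2)^{-1}\,d\operatorname{tr}\sigma_{x,s}^{[j]}$. For all $x\in\mathbb T^m$ and all $n$,*

$$\|C^{(n)}(x)\|\le K\sum_{j=0}^n\lambda^{(j-n)/2}P_j(x)^{1/2},$$

*where $K$ depends only on $\varrho$ and $s$.*

*Proof.* Fix a tiling and $\varphi\in C_c^\infty$. Put $L=\lambda^j$ and $g(u)=\xi_x\bigl(\varphi((\cdot-u)/L)\bigr)$, with a fixed reference tile. By unique ergodicity and (2), the mean over $\mathbb R$ of $|g|^2+L^2|g'|^2$ is at most $KLP_j(x)$.

On an interval $I$ of length $L$, this function is determined by a patch of length at most $KL$. Primitive substitutions are linearly recurrent [DHS], so that patch occurs in every interval of length $K'L$. Hence the average over $I$ is at most $K'$ times the mean over $\mathbb R$. Since

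$$\sup_I|g|^2\le\frac2L\int_I\bigl(|g|^2+L^2|g'|^2\bigr),$$

we obtain

$$\sup_{\mathbb R}|g|\le K_\varphi\,\lambda^{j/2}P_j(x)^{1/2}. \tag{11}$$

Let $\theta$ be smooth, equal to $0$ on $(-\infty,-\min s_a]$ and to $1$ on $[0,\infty)$. Let a supertile $\varrho^n(b)$ occupy $[u_1,u_2)$. Up to a phase, column $b$ of $B^{(n)}(x)$ equals $\xi_x\bigl(\theta(\cdot-u_1)-\theta(\cdot-u_2)\bigr)$.

The function $\varphi(v)=\theta(v)-\theta(v/\lambda)$ has compact support, and

$$\theta(v-u_1)-\theta(v-u_2)=\sum_{j=0}^{n-1}\Bigl[\varphi\Bigl(\frac{v-u_1}{\lambda^j}\Bigr)-\varphi\Bigl(\frac{v-u_2}{\lambda^j}\Bigr)\Bigr]+\lambda^{-n}\int_{u_1}^{u_2}\theta'\Bigl(\frac{v-u}{\lambda^n}\Bigr)du.$$

Apply (11) to $\varphi$ and to $\theta'$, and use $u_2-u_1\le K\lambda^n$. ∎

Put $\bar\ell=\max\ell_a$. Let $\mathcal P$ be the space of bounded $m\times m$ matrix functions on $\mathbb R$ that are transforms of distributions supported in $[0,\bar\ell]$.

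Transforms of distributions supported in a fixed compact interval satisfy $F=F*\vartheta$ for a fixed Schwartz function $\vartheta$. So elements of $\mathcal P$ are Lipschitz. Also, any family of such transforms with a common polynomial bound is precompact for locally uniform convergence.

**Proposition 3.** *Let $x$ be regular for the lengths $s$, and let $y$ be a limit point of $(S^nx)$. There is $F\in\mathcal P$ with*

$$F\sigma_yF^*=H_s(x)\,dt,\qquad\sup_t\|F(t)\|^2\le K_s\operatorname{tr}H_s(x),$$

*where $K_s$ does not depend on $x$ or $y$.*

*Proof.* For $j\le n$, replacing $x$ by $x+\lambda^{-n}ts$ translates $\sigma_{x,s}^{[j]}$ by at most $|t|$. Such a translation changes the kernel in $P_j$ by a factor of at most $2(1+t^2)$. So (5) gives

$$P_j(x+\lambda^{-n}ts)\le\pi\operatorname{tr}H_s(x)+(1+t^2)\,\delta_j,$$

where $\delta_j\to0$ and $\delta_j$ does not depend on $n$ or $t$. By Lemma 2, the functions $F_n$ in (3) satisfy

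$$\|F_n(t)\|\le K\sqrt{\operatorname{tr}H_s(x)}+(1+|t|)\,o(1).$$

Each $F_n$ is the transform of a measure supported in $[0,\max_a(s_n)_a]$. Pass to a subsequence along which $S^nx\to y$ and $F_n\to F$ locally uniformly. Then $F\in\mathcal P$, and $F$ satisfies the stated bound.

In (3), the left side tends to $H_s(x)\,dt$. The right side tends to $F\sigma_yF^*$, because $s_n\to\ell$. ∎

## 5. Periodic points and Theorem B

**Lemma 4.** *Let $S^py=y$ and $F\in\mathcal P$. Suppose that $F\sigma_yF^*$ has a bounded density whose $j$-th largest eigenvalue is bounded away from zero. Then $N(y)\ge j$.*

*Proof.* Put $\Lambda=\lambda^p$, $J(t)=C^{(p)}(y+t\ell)$ and $J_0=J(0)$. By (3), $h_y(t)=J(t)h_y(\Lambda t)J(t)^*$ a.e. Choose $t_0$ so that this identity, and the assumed bounds on $Fh_yF^*$, hold at every point $t_n=\Lambda^{-n}t_0$.

Put $v_0=h_y(t_0)^{1/2}$ and $v_n=J(t_n)v_{n-1}$. Then $v_nv_n^*=h_y(t_n)$. So the matrices $F(t_n)v_n$ are bounded, and their $j$-th singular values are bounded away from zero.

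The entries of $B^{(n)}$ are dominated by those of $M^n$. Hence $\|v_n\|\le K\Lambda^{n/2}$. Since $J$ and $F$ are Lipschitz,

$$v_n=J_0v_{n-1}+w_n,\qquad w_n=O(\Lambda^{-n/2}),\qquad F(t_n)v_n=F(0)v_n+o(1).$$

Let $\Pi_-,\Pi_0,\Pi_+$ be the spectral projections of $J_0$ for the eigenvalues inside, on and outside the unit circle. The recurrence gives $\Pi_-v_n\to0$. On the range of $\Pi=\Pi_0+\Pi_+$, the powers $J_0^{-i}$ grow at most polynomially. So the series

$$v=\Pi v_0+\sum_{i\ge1}J_0^{-i}\Pi w_i$$

converges, and $\Pi v_n=J_0^nv+o(1)$. Thus

$$F(t_n)v_n=F(0)J_0^n\Pi_0v+F(0)J_0^n\Pi_+v+o(1).$$

It follows that $F(0)J_0^n\Pi_+v$ grows at most polynomially. It is an exponential polynomial in $n$ whose bases all have modulus greater than $1$, so it vanishes. Hence $F(t_n)v_n$ is within $o(1)$ of a matrix of rank at most $\operatorname{rank}\Pi_0=N(y)$. This forces $N(y)\ge j$. ∎

**Lemma 5.** *Let $X=SX$ be a subtorus. If $N(x)\ge j$ at every rational periodic point of $X$, then $\mathcal L_j(X)\ge\frac j2\log\lambda$.*

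*Proof.* Fix $n$. For every large prime $q$, the map $S$ permutes the $q$-torsion subgroup $X[q]$. Let $p$ be a common multiple of $n$ and of the order of this permutation. For $x\in X[q]$, the matrix $\wedge^jC^{(p)}(x)$ has an eigenvalue of modulus $1$. So

$$1\le\|\wedge^jC^{(p)}(x)\|\le\prod_{0\le i<p/n}\|\wedge^jC^{(n)}(S^{in}x)\|.$$

Hence the average of $\log\|\wedge^jC^{(n)}\|$ over $X[q]$ is nonnegative. This function is upper semicontinuous, and $X[q]$ equidistributes as $q\to\infty$. So its integral over $X$ is nonnegative. ∎

**Proof of Theorem B(1).** By Lemma 1 and ergodicity, there is a regular $x\in X_\ell$ with $\operatorname{rank}H(x)\ge r$ whose orbit accumulates at every point of $X_\ell$. Proposition 3 and Lemma 4 give $N(y)\ge r$ for every periodic $y\in X_\ell$, including $y=0$. Lemma 5, with $j=r+1$, gives a rational periodic point with $N(y)\le r$. ∎

**Proof of Theorem B(2).** Assume $c\ne0$, since otherwise there is nothing to prove. Let $v$ be a valuation on $\overline{\mathbb Q}\subset\mathbb C$ lying over a prime $q$. We must show that $r\,v(\lambda)\le2v(c)$. We use a periodic orbit on which $S$ acts as a power of Frobenius, as in [BoS].

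On $X_\ell=\widehat G$ put $U=|\det B|^2/c^2$. This is an element of the group ring $\mathbb Z[G]$. It is nonzero modulo $q$, because $\mathbb F_q[G]$ is a domain.

Multiplication by $\lambda$ acts on the lattice $G$ by a nonsingular integer matrix $A_G$. Let $q^b$ be the exact power of $q$ dividing $\det A_G$. For $n>b$, the $q$-part of the finite group $G/(q^n-A_G)G$ has order $q^b$. Let $Z_n$ be the quotient of that group by its $q$-part.

If $g\in G$ maps to zero in $Z_n$, then $(q^n-A_G)^{-1}q^bg$ is a lattice vector. For fixed $g\ne0$ this vector is nonzero and tends to $0$ as $n\to\infty$. So, for large $n$, the finitely many frequencies of $U$ have distinct images in $Z_n$.

The order of $Z_n$ is prime to $q$. Fourier inversion on $Z_n$ therefore gives a character $x$ of $Z_n$ with $v(U(x))=0$. As a point of $X_\ell$, it has order prime to $q$ and satisfies $Sx=q^nx$. So it is periodic, of some period $p$. Modulo the maximal ideal of $v$ we have $U(S^ix)\equiv U(x)^{q^{ni}}$. Thus $v(U(S^ix))=0$ for all $i$, and

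$$v\bigl(|\det B^{(p)}(x)|^2\bigr)=2p\,v(c).$$

On the other hand, $|\det B^{(p)}(x)|^2=\prod\alpha\bar\alpha$, where $\alpha$ runs over the eigenvalues of $B^{(p)}(x)$. These are algebraic integers. By part (1), at least $r$ of the factors $\alpha\bar\alpha$ equal $\lambda^p$. Hence $rp\,v(\lambda)\le2p\,v(c)$. ∎

## 6. Other tile lengths and Theorem C

For general lengths $s$, the orbit of a typical point $ts$ need not accumulate at any periodic point. We deal with this by a zero–one law.

Fix $s$, and fix $\kappa\ge\max(K_s,K_\ell)$. Put

$$\mathcal W=\{y\in\mathbb T^m:\ \operatorname{tr}(F\sigma_yF^*)=dt\text{ for some }F\in\mathcal P\text{ with }\sup\|F\|^2\le\kappa\}.$$

This set has three properties.

- **(W1)** It is closed, by the compactness noted before Proposition 3. It is invariant under translation by $\mathbb R\ell$, and hence by $X_\ell$.
- **(W2)** If $y\in\mathcal W$, then $\operatorname{tr}\sigma_y\ge\kappa^{-1}dt$.
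- **(W3)** If $x$ is regular for $s$ with $H_s(x)\ne0$, or for $\ell$ with $H(x)\ne0$, then $\operatorname{dist}(S^nx,\mathcal W)\to0$. This follows from Proposition 3.

Put $R=\bar\ell+2$. Say that $y$ has *property* (P) if every finitely supported complex measure $\psi$ on $\mathbb R$ with $\psi*\gamma_y=0$ on $[-R,R]$ vanishes on $[-1,1]$.

Every $y\in\mathcal W$ has property (P). Indeed, $F^*F$ is the transform of a distribution $g$ supported in $[-\bar\ell,\bar\ell]$, and $\operatorname{tr}(g*\gamma_y)=\delta_0$. So $\psi=\operatorname{tr}(g*\psi*\gamma_y)$ vanishes on $(-2,2)$.

The next lemma is a partial converse. Its second step uses the dimension-counting method of [El, KLS].

**Lemma 6.** *If $y$ has property* (P), *then $\sigma_{y+x}$ is not singular for some $x\in X_\ell$.*

*Proof.* Suppose that all these measures are singular. Write $\gamma_y(u)$ for the mass of $\gamma_y$ at $u$. It vanishes off $G$, and $\gamma_{y+x}(u)=x(u)\gamma_y(u)$ for $x\in X_\ell=\widehat G$.

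Let $\mathcal H$ be the Hilbert space of square-summable functions $[-R,R]\to\mathbb C^{m\times m}$, with counting measure. For $v\in\mathbb R$ define $a_v\in\mathcal H$ by $a_v(u)=\gamma_y(u-v)$.

*Step 1. If $|v|\le1$, then $a_v$ lies in the closed span of the $a_{v'}$ with $v'\in v+G$ and $|v'|>1$.*

Otherwise there is $g\in\mathcal H$, supported in $v+G$, such that

$$\eta(v')=\sum_u\operatorname{tr}\bigl(g(u)\gamma_y(u-v')\bigr)$$

vanishes for $|v'|>1$ but not at $v$. For $|v'|\le1$ only finitely many atoms of $\gamma_y$ enter, so $\eta$ is square summable. For $x\in X_\ell$ put

$$g_x=\sum_ug(u)\,x(v-u)\,\delta_{-u},\qquad\eta_x=\sum_{v'}\eta(v')\,x(v-v')\,\delta_{-v'}.$$

By orthogonality of characters, both series converge in $L^2(X_\ell)$ with values in the Sobolev space $H^{-1}(\mathbb R)$. For a.e. $x$ they define compactly supported distributions, and

$$\operatorname{tr}(g_x*\gamma_{y+x})=\eta_x.$$

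To verify this, pair both sides with a test function and compare Fourier coefficients in $x$. Only finitely many atoms of $\gamma_y$ are involved.

Now take transforms. The left side becomes a singular measure, and the right side becomes a continuous function. So $\eta_x=0$ for a.e. $x$. Hence $\eta=0$, a contradiction.

*Step 2. Counting dimensions.*

For a closed subspace $E\subset\mathcal H$, let $\tau_u(E)\in[0,m^2]$ be the trace of the diagonal block at $u$ of the orthogonal projection onto $E$. It is monotone in $E$ and continuous along increasing unions. Also $\sum_u\tau_u(E)=\dim E$.

Choose a basis of the lattice $G$, and let $G_L$ be the cube of radius $L$ in these coordinates. For $|u|\le R$ put

$$E(u)=\overline{\operatorname{span}}\{a_v:v\in u+G\},\qquad E_L(u)=\operatorname{span}\{a_v:v\in u+G_L,\ |v|>1\}.$$

The function $u\mapsto\tau_u(E_L(u))$ is a step function. By Step 1,

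$$\Delta_L(u):=\tau_u(E(u))-\tau_u(E_L(u))\downarrow0\qquad(L\to\infty).$$

Fix $L$ with $\int_{-R}^R\Delta_L\le1$. Put $R'=R+\max_{v\in G_L}|v|$. Choose $L'$ so that $G_{L'}$ contains all atoms of $\gamma_y$ in $[-R-R',R+R']$.

For $\theta\in\mathbb R$ and $n>L$, let $E'$ be the span of the $a_v$ with $v\in\theta+G_n$ and $|v|\le R'$. Let $E''$ be the span of those among them with $|v|>1$. By (P),

$$\dim E'-\dim E''=\#\bigl((\theta+G_n)\cap[-1,1]\bigr).$$

Both spaces are supported in $\theta+G_{n+L'}$. For $u\in(\theta+G_{n-L})\cap[-R,R]$ we have $E_L(u)\subset E''\subset E'\subset E(u)$. Therefore

$$\#\bigl((\theta+G_n)\cap[-1,1]\bigr)\le\sum_{\substack{u\in\theta+G_{n-L}\\ |u|\le R}}\Delta_L(u)+m^2\,\#\bigl((\theta+(G_{n+L'}\setminus G_{n-L}))\cap[-R,R]\bigr).$$

Integrating over $\theta\in\mathbb R$ gives

$$2\,\#G_n\le\#G_{n-L}+2Rm^2\,\#(G_{n+L'}\setminus G_{n-L}).$$

This is false for large $n$. ∎

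Let $\mathcal R$ be the countable ring generated by the trigonometric polynomials $y\mapsto\gamma_y(u)_{ab}$. Call a point of a subtorus $X$ *generic in $X$* if every element of $\mathcal R$ that vanishes there vanishes on all of $X$. Almost every point of $X$ is generic.

**Proposition 7.** *Suppose that $\mathcal W$ contains a generic point of a subtorus $X$. Then $0\in\mathcal W$. If moreover $SX=X$, then $X\subset\mathcal W$.*

*Proof.* Property (P) says that for every finite $V\subset\mathbb R$,

$$\operatorname{rank}(a_v)_{v\in V}=\operatorname{rank}(a_v)_{v\in V,\,|v|>1}+\#(V\cap[-1,1]).$$

The minors of these matrices belong to $\mathcal R$. So (P), which holds at one generic point, holds at every generic $y\in X$.

By Lemma 6, the coset $y+X_\ell$ then contains a regular point $y'$ with $H(y')\ne0$. Since $S^ny'-S^ny\in X_\ell$, (W1) and (W3) give

$$\operatorname{dist}(S^ny,\mathcal W)\to0\quad\text{for a.e. }y\in X. \tag{12}$$

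If $SX=X$, then $S$ preserves Haar measure on $X$. So (12) puts almost every point of $X$ in the closed set $\mathcal W$, and $X\subset\mathcal W$.

In general, cover $\mathbb T^m$ by finitely many open sets of diameter less than $\varepsilon$, say $N_\varepsilon$ of them. For each $n$, the preimage in $X$ of one of them under $S^n$ has measure at least $1/N_\varepsilon$. Translating this preimage so that it contains $0$ shows that $\{y\in X:\operatorname{dist}(S^ny,0)<\varepsilon\}$ has measure at least $1/N_\varepsilon$. With (12), this gives $\operatorname{dist}(0,\mathcal W)\le\varepsilon$. So $0\in\mathcal W$. ∎

The maximal spectral type of the flow with lengths $\mathbf 1$ is the lift to $\mathbb R$ of that of the subshift; see [BeS, Lemma 5.6]. So it suffices to consider flows.

**Proof of Theorem C(1).** Suppose that the flow with lengths $s$ is not singular. By (4), after replacing $s$ by some $s_n$, there is a bounded set $E\subset\mathbb R$ of positive measure such that $H_s(ts)\ne0$ for $t\in E$. Define $\mathcal W$ with this $s$.

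Choose $n_i\to\infty$ such that

$$a(z)=\lim_i\langle z,S^{n_i}s\rangle\in[-\infty,\infty]$$

exists for every $z\in\mathbb Z^m$. The sets $\Gamma_1=\{z:a(z)\text{ is finite}\}$ and $\Gamma_0=\{z:a(z)=0\}$ are subgroups with torsion-free quotients. So their annihilators $Y=\Gamma_1^\perp$ and $X=\Gamma_0^\perp$ are subtori. Choose $s'\in\mathbb R^m$ with $\langle z,s'\rangle=a(z)$ on $\Gamma_1$. The group $\mathbb Rs'+Y$ has annihilator $\Gamma_0$, so it is dense in $X$.

Let $t$ be uniform on $E$, and let $y$ be independent of $t$ and Haar distributed on $Y$. By the Riemann–Lebesgue lemma applied to Fourier coefficients, the law of $tS^{n_i}s$ converges to the law of $ts'+y$. By (W1) and (W3), $ts'+y\in\mathcal W$ almost surely.

A trigonometric polynomial that does not vanish identically on $X$ pulls back to a nonzero real-analytic function on $\mathbb R\times Y$. So $ts'+y$ is almost surely generic in $X$.

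Thus $\mathcal W$ contains a generic point of $X$, and Proposition 7 gives $0\in\mathcal W$. By (W2) and Theorem A, $r(X_\ell)\ge1$. ∎

**Proof of Theorem C(2).** We use the intermediate condition

(e) $X_{\mathbf 1}\subset\mathcal W$ for some $\kappa$.

*(a) ⇒ (e).* Run the preceding proof, starting from $s=\mathbf 1$. For $z\in\mathbb Z^m$, the integer sequence $\langle z,S^n\mathbf 1\rangle$, $n\ge m$, is a linear recurrence. No ratio of two of its distinct characteristic roots is a root of unity. By the Skolem–Mahler–Lech theorem [EPSW], it vanishes identically or has only finitely many zeros. Hence $z\in\Gamma_0$ exactly when it vanishes identically, and $X=X_{\mathbf 1}$. Apply Proposition 7.

*(e) ⇒ (b).* Let $X=X_{\mathbf 1}$. Let $\Phi\ge0$ be continuous on $X$, and let $w\in C_c^\infty(\mathbb R)$ be a probability density. Then

$$\int_X\Phi\operatorname{tr}H_n\,dx=\int_X\int w(t)\,\Phi(x+t\ell)\operatorname{tr}H_n(x+t\ell)\,dt\,dx.$$

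By (1), (W2) and Fatou, the lower limit of this is at least $\kappa^{-1}\int\Phi$.

Now put $s=\lambda^{-m}S^m\mathbf 1$, so that $\mathbb Rs\subset X$. Take $\Phi(y)=\int w(t)\Psi(y-ts)\,dt$, where $\Psi$ is a continuous probability density on $X$. Using (1) for the lengths $s$, we get

$$\int_X\Psi(x)\int w\,d\operatorname{tr}\sigma_{x,s}\,dx=\lim_n\int_X\Phi\operatorname{tr}H_n\,dx\ge\kappa^{-1}.$$

Let $\Psi$ concentrate at $0$. By continuity, $\operatorname{tr}\sigma_{0,s}\ge\kappa^{-1}dt$. Now (4) gives (b).

*(b) ⇒ (a)* is trivial.

*(e) ⇒ (d)* is Lemma 4 with $j=1$.

*(d) ⇒ (c)* follows from Lemma 5.

*(c) ⇒ (e).* By Lemma 1, $H\ne0$ on a subset of $X_{\mathbf 1}$ of positive measure. By Poincaré recurrence and (W3), almost every point of this subset lies in $\mathcal W$. So $\mathcal W$ contains a generic point of $X_{\mathbf 1}$, and Proposition 7 applies. ∎

## 7. Proof of Corollary D

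By Theorem C(1), it suffices to show in each case that $r=r(X_\ell)$ is zero.

**(1)** The first statement follows from Theorem B(1). In the irreducible Pisot and Salem cases, all eigenvalues other than $\lambda$ have modulus at most $1$.

Now suppose that the characteristic polynomial is irreducible and that an eigenvalue $\alpha$ satisfies $\alpha\bar\alpha=\lambda$. The three conjugates $\alpha,\bar\alpha,\lambda$ have the same nonzero norm from the splitting field. That norm equals its own square, so it is $1$. Hence $|\det M|=1$.

**(2)** Suppose $r\ge1$. By Theorem B(1), the second eigenvalue is $\pm\sqrt\lambda$, so $\lambda^3=(\det M)^2$. Thus $\det M\ne0$, and $\lambda$ is not a unit.

We use an identity from [RS]; see also [So3]. Write $B=B(k\ell)$. Telescoping along $\varrho(b)$ gives $\sum_a(1-e(k\ell_a))B_{ab}=1-e(k\lambda\ell_b)$. Therefore

$$(1-e(k\ell_2))\det B=\bigl(B_{11}+e(k\lambda\ell_1)B_{12}\bigr)-\bigl(B_{12}+e(k\lambda\ell_2)B_{11}\bigr).$$

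The two brackets list the positions of the letter $1$ in $\varrho(12)$ and in $\varrho(21)$. So the right side has coefficients in $\{0,\pm1\}$. It is not identically zero, because $\det M\ne0$. Hence $c=1$, and Theorem B(2) makes $\lambda$ a unit. This is a contradiction.

**(3)** If the first letters are distinct, then $B(k\ell)$ is a permutation matrix plus terms of strictly positive frequency. So $\det B(k\ell)$ has constant term $\pm1$, and $c=1$. Since $\lambda$ is not a unit, Theorem B(2) gives $r=0$. For last letters, reverse all words. ∎
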